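\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\GL{\operatorname{GL}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\Tr{\operatorname{Tr}}
\def\Gr{\operatorname{Gr}}
\def\IC{\mathrm{IC}}
\def\IH{\mathit{IH}}
\def\PH{\mathit{PH}}
\def\PIH{\mathit{PIH}}
\def\vin{\operatorname{in}}
\def\vout{\operatorname{out}}
\def\ov{\overline}
\def\mc#1{\mathcal{#1}}
\def\mf#1{\mathfrak{#1}}
\def\bv{\mathbf{v}}
\def\bM{\mathbf{M}}
\def\bMM{\mathbf{M}^{\circ}}
\def\bMss{\mathbf{M}^{\mathrm{ss}}}
\def\GIT{/\hspace{-3pt}/}
\def\MM{\mathcal{M}}
\def\MMs{\mathcal{M}^{\mathrm{s}}}
\def\M{\mathfrak{M}}
\def\Ms{\mathfrak{M}^{\mathrm{s}}}
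\def\nil{\mathrm{nil}}
\def\gen{\mathrm{gen}}

\begin{document}
\title{The Purity Conjecture for Multiplicative Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yamakawa showed that the quiver variety and the multiplicative quiver variety
are complex analytically isomorphic near their nilpotent subvarieties.
We prove that this local isomorphism determines a global invariant.
For every quiver, dimension vector and stability parameter, it identifies
the intersection cohomology of the quiver variety with the pure part of the
intersection cohomology of the multiplicative one.
The two also have the same graded dimension for every non-resonant deformation parameter.
When all semistable points are stable, the pure part is a ring independent of the
parameters, whose Poincar\'e polynomial is given by the Kac polynomial.
This proves Hausel's purity conjecture for arbitrary quivers, as well as
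the purity conjecture of Hausel, Letellier and Rodriguez-Villegas for
character varieties of punctured surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s1}

The subject of this paper is the comparison between the cohomology of a quiver variety
and that of its multiplicative analogue.

We begin with the two objects. Let $Q=(I,\Omega)$ be a finite quiver, with loops and
multiple arrows allowed, and let $H=\Omega\sqcup\ov\Omega$ be the arrow set of its double.
Let $V$ be an $I$-graded vector space with dimension vector $\bv\neq0$.
The group $G=\prod_i\GL(V_i)$ acts on
$\bM=\bigoplus_{h\in H}\Hom(V_{\vout(h)},V_{\vin(h)})$ with moment map
\[
\mu(x)=\sum_{h\in\Omega}(x_hx_{\ov h}-x_{\ov h}x_h).
\]
For $\zeta\in\C^I$ and $\theta\in\Q^I$ with $\theta\cdot\bv=0$, Nakajima's
{\em quiver variety}~\cite{Nak} is the quotient
$\M_{\zeta,\theta}(V)=(\mu^{-1}(\zeta)\cap\bMss_\theta)\GIT G$ of the $\theta$-semistable locus.
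Crawley-Boevey and Shaw~\cite{CS} replaced $\mu$ by
\begin{equation}\label{e:Phi}
\Phi(x)=\prod_{h\in\Omega}(1+x_hx_{\ov h})(1+x_{\ov h}x_h)^{-1}\in G,
\end{equation}
which is defined on the open set $\bMM$ where all the factors are invertible.
For $q\in(\C^\times)^I$ this leads to the {\em multiplicative quiver variety}
$\MM_{q,\theta}(V)=(\Phi^{-1}(q)\cap\bMss_\theta)\GIT G$.
The stable loci $\Ms_{\zeta,\theta}(V)$ and $\MMs_{q,\theta}(V)$ are smooth of dimension
\[
d=2-2\sum_{i\in I}v_i^2+\sum_{h\in H}v_{\vout(h)}v_{\vin(h)}
\]
when they are non-empty.

Yamakawa~\cite[Theorem 1.1]{Yam} proved that the nilpotent subvarieties
$\mc L\subset\MM_{1,\theta}(V)$ and $\mf L\subset\M_{0,\theta}(V)$ have
complex analytically isomorphic neighborhoods.
The scaling action contracts $\M_{0,\theta}(V)$ to $\mf L$, so his theorem gives a map
in intersection cohomology
\begin{equation}\label{e:map}
\IH^*(\MM_{1,\theta}(V))\longrightarrow H^*(\mc L,\IC)\simeq H^*(\mf L,\IC)
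\simeq\IH^*(\M_{0,\theta}(V)).
\end{equation}
The local statement has since been extended: Kaplan and Schedler~\cite{KS} showed that
a multiplicative quiver variety is formally isomorphic to a quiver variety at every point,
and Davison~\cite{Dav} proved an \'etale local structure theorem for 2-Calabi--Yau categories.
Local results do not determine the kernel of \eqref{e:map}, which is non-zero
already for one loop and $\bv=1$, where the two varieties are
$\C^2\setminus\{1+xy=0\}$ and $\C^2$.

The expected global statement is Hausel's {\em purity conjecture}: the cohomology of the
quiver variety should be the {\em pure part} $\PH^*=\bigoplus_kW_kH^k$ of the cohomology
of the multiplicative one. It was stated first for character varieties
(see \cite{HR,HLR0,HLR1} and \cite[\S1]{Yam}), and it is formulated for arbitrary quivers
in \cite[\S1.1]{MN2}. McGerty and Nevins proved that both sides are generated by
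tautological classes, assuming connectedness on the multiplicative side~\cite{MN1,MN2}.
Recently Schiffmann and Vasserot~\cite{SV} proved the conjecture for the twisted
character variety of a closed surface, which corresponds to a quiver with one vertex.
They leave open the case of punctured surfaces. (A Morse-theoretic approach for
indivisible type was proposed in the preprint \cite{Kom}.)

We prove the conjecture for every quiver, and without assuming smoothness.
Write $\PIH^k=W_k\IH^k$. We call $\zeta$ {\em non-resonant} if, for dimension vectors
$0\leq\alpha\leq\bv$ with $\theta\cdot\alpha=0$, the number $\zeta\cdot\alpha$ is never
a non-zero element of $2\pi\sqrt{-1}\,\Z$.

\begin{theorem}[proved in \S\ref{s6}]\label{t:A}
Let $Q$, $V$ and $\theta$ be arbitrary.

{\rm (i)} The map \eqref{e:map} restricts to an isomorphism
\[
\PIH^*(\MM_{1,\theta}(V))\xrightarrow{\ \sim\ }\IH^*(\M_{0,\theta}(V)).
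\]

{\rm (ii)} If $\zeta$ is non-resonant and $q=\exp\zeta$, then for all $k$,
\[
\dim\PIH^k(\MM_{q,\theta}(V))=\dim\IH^k(\M_{\zeta,\theta}(V)).
\]
\end{theorem}

Some hypothesis on $\zeta$ is needed: for one vertex, $\bv=1$ and $\zeta=2\pi\sqrt{-1}$,
only the additive variety is empty.
In the smooth case we also obtain the ring structure, and we can allow every $q$,
including those with no additive counterpart. Put $\ov G=G/\C^\times$ and
$H^*_{\ov G}=H^*(B\ov G,\Q)$. Let $A_\bv$ be the Kac polynomial, which counts the
absolutely indecomposable representations of $Q$ of dimension $\bv$ over finite fields.

\begin{theorem}[proved in \S\ref{s5}]\label{t:B}
There is a graded ideal $J\subset H^*_{\ov G}$, depending only on $Q$ and $V$,
with the following properties.

{\rm (i)} If $q^{\bv}=1$ and $\MM_{q,\theta}(V)=\MMs_{q,\theta}(V)$, then the
tautological map induces a ring isomorphism $H^*_{\ov G}/J\simeq\PH^*(\MM_{q,\theta}(V))$.

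{\rm (ii)} If $\zeta\cdot\bv=0$ and $\M_{\zeta,\theta}(V)=\Ms_{\zeta,\theta}(V)$, then the
tautological map induces a ring isomorphism $H^*_{\ov G}/J\simeq H^*(\M_{\zeta,\theta}(V))$.

{\rm (iii)} $\sum_k\dim(H^*_{\ov G}/J)^{2k}\,u^{d/2-k}=A_\bv(u)$.
\end{theorem}

From this we deduce the purity conjecture for generic character varieties of any genus
with any number of punctures, and Hausel's statement about the monodromy map
(Corollary~\ref{c:char}). The degree zero parts of our results give the following.

\begin{corollary}\label{c:conn}
{\rm (i)} For all $q$ and $\theta$, the variety $\MMs_{q,\theta}(V)$ is empty or connected.

{\rm (ii)} If $\bv$ is a root and $q^\bv=1$, then $\MM_{q,\theta}(V)$ is non-empty.

{\rm (iii)} If $\zeta$ is non-resonant, for instance if $\zeta=0$, then
$\MM_{\exp\zeta,\theta}(V)$ is empty or irreducible.
\end{corollary}

The connectedness of multiplicative quiver varieties was raised in \cite[\S7]{ST};
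Shu~\cite{Shu} recently proved irreducibility for tame character varieties.
We do not compute the pure intersection cohomology when there are strictly semistable
points and $q$ has no non-resonant logarithm.

The proof uses a smooth family of varieties, obtained by adding a flag and a cyclic vector.
The first step shows that its cohomology is locally constant in the eigenvalues of $\Phi$,
including the non-generic ones. This connects generic parameters with Yamakawa's theorem.
For character varieties and generic eigenvalues, local constancy was proved by
Mellit~\cite{Mel3} by a different method.
The second step is a moving lemma, by which a loop of the quiver and a handle of a surface
give the same pure cohomology.
For a quiver with one vertex we then finish by comparing total dimensions, using theorems of
Mellit. The idea of counting the pure part by the middle Betti number through hard Lefschetz
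is the one used in \cite{SV}, and it is anticipated in \cite[\S4.4]{HR}.
We reach other quivers by torus localization, as was done for Kac polynomials in \cite{FW}.
Finally we remove the flag by passing to a sign component, as in \cite{HLR2,Let,Mel3}.

The sections have the following contents:
\begin{itemize}
\item \S\ref{s2} collects facts on weights and on the map $\Phi$.
\item \S\ref{s3} introduces the varieties with a flag and proves local constancy.
\item \S\ref{s4} computes their pure cohomology.
\item \S\ref{s5} treats the smooth case, and \S\ref{s6} the singular case.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Notation and convention}

We work over $\C$. Cohomology has rational coefficients unless a complex local system is
specified. Subspaces of $V$ are $I$-graded. We use the following notation.
\begin{itemize}
\item $n=\sum_iv_i$, and $q^\alpha=\prod_iq_i^{\alpha_i}$.
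\item $\mf g\subset\End V$ is the Lie algebra of $G$, with the trace form.
$G_1\subset G$ is the kernel of $\det_V$.
\item $\ov K=K/\C^\times$ and $H^*_{\ov K}=H^*(B\ov K)$, for $\C^\times\subset K\subset G$.
\item $x_h$ is viewed as an endomorphism of $V$, and $g_h=1+x_hx_{\ov h}\in G$.
\item $N_\theta=N_\theta(V)=(\bMM\cap\bMss_\theta)\GIT G$. It is projective over $N_0$,
and $N_\theta^\nil$ is the fiber over $[0]$. We call $x$ {\em nilpotent} if $0\in\ov{G\cdot x}$.
\end{itemize}
A point $x$ is $\theta$-semistable if $\theta\cdot\dim V'\leq0$ for all $x$-invariant
subspaces $V'$; see \cite{King}.
The product \eqref{e:Phi} is taken in a fixed total order on $\Omega$. Other orderings
of the factors give isomorphic varieties~\cite[Theorem 1.4]{CS}.
For every $x$-invariant subspace $V'$ we have
\begin{equation}\label{e:det}
\det(\Phi(x)|_{V'})=1,\qquad\Tr(\mu(x)|_{V'})=0.
\end{equation}

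\subsection{Pure part}

If $Z$ is smooth, then $H^k(Z)$ has weights $\geq k$, and the restriction
$\PH^*(Z)\to\PH^*(Z')$ to an open subset is surjective.
The functors $W_k$ are exact~\cite{Del}.

We use Saito's mixed Hodge modules and the decomposition theorem for them~\cite{Sai}.
All functors are derived. For irreducible $Z$ we normalize $\IC_Z$ so that it is
generically the constant sheaf in degree $0$ and weight $0$. In general $\IC_Z$ is the sum
of these complexes over the reduced irreducible components.

\begin{lemma}\label{l:family}
Let $S$ be smooth and connected, and let $\Pi\colon Z\to N\times S$ be proper.
Suppose that the induced map $f\colon Z\to S$ is smooth of constant relative dimension,
and that the sheaves $R^jf_!\Q$ are locally constant.

{\rm (i)} For any direct summand $\mc F$ of $\Pi_*\Q$, the dimensions of the spaces
$W_mH^k(N,\mc F|_s)$ do not depend on $s\in S$.

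{\rm (ii)} A class in $H^*(Z)$ that vanishes on one fiber of $f$ vanishes on every fiber.
\end{lemma}

\begin{proof}
By relative Poincar\'e duality, $R^kf_*\Q$ is locally constant and the base change maps
$(R^kf_*\Q)_s\to H^k(Z_s)$ are isomorphisms. This gives (ii).
Both properties pass to direct summands. Hence the spaces $H^k(N,\mc F|_s)$ are the fibers of
a smooth mixed Hodge module, that is, of a variation of mixed Hodge structure.
\end{proof}

\subsection{The local isomorphism}

We need Yamakawa's theorem in the following form, which is obtained in the proof of
\cite[Proposition 3.8]{Yam}.

\begin{theorem}[{\cite[\S3.3]{Yam}}]\label{t:Yam}
There are analytic open neighborhoods $\mc U,\mc U'$ of $0\in\bM$, saturated for
$\bM\to\bM\GIT G$, and a $G$-equivariant biholomorphic map $\psi\colon\mc U\to\mc U'$
such that $\psi(0)=0$ and $\mu\circ\psi=\log\circ\,\Phi$.
\end{theorem}

Here $\log$ is the equivariant inverse of $\exp$ near the unipotent elements.
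A subspace $V'$ is $x$-invariant exactly when $\lim_{z\to0}\lambda(z)\cdot x$ exists,
where $\lambda$ has weight $1$ on $V'$ and weight $0$ on a complement.
Thus $x$ and $\psi(x)$ have the same invariant subspaces.
Also $\psi$ maps the set of nilpotent points onto itself.

\subsection{Differential of the group-valued moment map}

For $h\in\Omega$ put
\[
R_h=R_{\ov h}=g_{\ov h}^{-1}\prod_{h'\in\Omega,\ h'>h}g_{h'}g_{\ov{h'}}^{-1},
\]
and for $h\in H$ put $y_h=R_h^{-1}x_hR_h$. The map $x\mapsto y$ from $\bMM$ to $\bM$
is $G$-equivariant.

\begin{lemma}\label{l:diff}
{\rm (i)} The points $x$ and $y$ have the same invariant subspaces and the same
commutant in $\mf g$.

{\rm (ii)} Let $h\in H$ and $\beta\in\Hom(V_{\vin(h)},V_{\vout(h)})$.
The tangent vector whose only component is $\delta x_{\ov h}=g_{\ov h}R_h\beta R_h^{-1}$
satisfies $\Phi^{-1}\delta\Phi=\pm[y_h,\beta]$, with the sign $+$ for $h\in\Omega$
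and $-$ for $h\in\ov\Omega$.

{\rm (iii)} An element of $\mf g$ orthogonal to the image of $(\Phi^{-1}d\Phi)_x$
commutes with $x$.
\end{lemma}

\begin{proof}
Let $\mc A_x$ and $\mc A_y$ be the subalgebras of $\End V$ generated by the projections
to the $V_i$ together with $x$ and $y$ respectively. They contain the inverses of their
invertible elements, so $\mc A_y\subset\mc A_x$.
Let $h\in\Omega$, and assume by descending induction that $P=g_{\ov h}R_h$ lies in $\mc A_y$.
Then $1+y_{\ov h}y_h=P^{-1}g_{\ov h}P$ shows that $g_{\ov h}\in\mc A_y$.
Hence $R_h$, $x_h$ and $x_{\ov h}$ lie in $\mc A_y$. Thus $\mc A_x=\mc A_y$, which gives (i).

For (ii), put $\beta'=R_h\beta R_h^{-1}$. As $x_hg_{\ov h}=g_hx_h$, we have
$g_h^{-1}\delta g_h=x_h\beta'$ and $g_{\ov h}^{-1}\delta g_{\ov h}=\beta'x_h$.
Therefore $\Phi^{-1}\delta\Phi=\pm R_h^{-1}[x_h,\beta']R_h$.
By (ii), an element as in (iii) commutes with every $y_h$, and we conclude by (i).
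\end{proof}

\section{Multiplicative quiver variety with a flag}\label{s3}

\subsection{Definition}

Choose an ordered basis $e_1,\dots,e_n$ of $V$ consisting of homogeneous vectors, and let
$F_a$ be the span of $e_1,\dots,e_a$. The stabilizer of the flag $F$ is a Borel subgroup
$B=TU$ of $G$, where $T$ is diagonal and $U$ is unipotent. Their Lie algebras are
$\mf b,\mf t,\mf u$. Put $\nu=\dim U$ and $T_1=T\cap G_1$. Let
\[
Y=Y(V)=\Phi^{-1}(B),
\]
and let $f\colon Y\to T_1$ be the diagonal part of $\Phi$.
Let $Y^\theta\subset Y$ be the open set of $\theta$-semistable points $x$ such that
no proper $x$-invariant subspace $V'$ with $\theta\cdot\dim V'=0$ contains $e_1$.
In particular $Y^0$ is the locus where $e_1$ generates $V$. We define
\[
X^\theta=X^\theta(V)=Y^\theta/\ov B.
\]
We write $X_t^\theta$ for the fiber of $f\colon X^\theta\to T_1$ over $t$, and
$L^\theta\subset X_1^\theta$ for the locus where $x$ is nilpotent.

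\begin{proposition}\label{p:smooth}
The map $Y^\theta\to X^\theta$ is a principal $\ov B$-bundle, $X^\theta\to N_\theta$ is
projective, and $f\colon X^\theta\to T_1$ is smooth of relative dimension $d+2\nu$.
\end{proposition}

\begin{proof}
Consider the pairs $(x,e)$, with $x\in\bMM$ and $e$ a vector at the vertex of $e_1$, that
satisfy the above stability condition. By \cite[\S3]{ER} they form a principal $G$-bundle
over a variety projective over $N_\theta$. The flags of the type of $F$ that begin with
$\C e$ form a bundle of flag varieties over this variety, and $X^\theta$ is the closed subset
where $\Phi(x)$ preserves the flag.

Let $x\in Y^\theta$, and let $\eta\in\mf g$ be orthogonal to $\mf u$ and to the image of
$\Phi^{-1}d\Phi$. Then $\eta\in\mf b$, and $\eta$ commutes with $x$ by Lemma~\ref{l:diff}.
Since $\ov B$ acts freely, $\eta$ is a scalar. So $\Phi\colon\bMM\to G_1$ is transversal
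at $x$ to the coset $f(x)U$. This proves smoothness and gives the dimension.
\end{proof}

Let $T_1^\gen$ be the dense open set of those $t\in T_1$ whose coordinates are distinct
and have no proper non-empty subproduct equal to $1$.
By \eqref{e:det}, a point of $Y$ over $T_1^\gen$ has no invariant subspace other than $0$ and $V$.
Moreover $U$ acts simply transitively on $tU$ by conjugation for $t\in T_1^\gen$. Hence
\begin{equation}\label{e:gen}
X^\theta|_{T_1^\gen}=\Phi^{-1}(T_1^\gen)/\ov T .
\end{equation}

\begin{proposition}\label{p:indep}
Let $\pi\colon X^\theta\to N_0\times T_1$ be the natural map. Up to isomorphism, the complex of
mixed Hodge modules $\pi_*\Q$ depends neither on $\theta$ nor on the order of the basis.
\end{proposition}

\begin{proof}
By \eqref{e:gen} this holds over $T_1^\gen$. By the decomposition theorem it is enough to show
that the support of each simple summand dominates $T_1$. Suppose that the image of a support
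has a proper closure in $T_1$. Near a general point of this image there is a function $u$
vanishing on it with $du\neq0$. The summand then has non-zero vanishing cycles for $u$.
But $\phi_u\pi_*\Q=\pi_*\phi_{u\circ f}\Q=0$, because $\pi$ is proper and $u\circ f$ is smooth.
\end{proof}

\subsection{Vanishing of twisted cohomology}

For $\chi\in(\C^\times)^n$, let $\mc K_\chi$ be the rank one local system on $T$ with
monodromy $\chi_a$ in the coordinate $t_a$. We use the same symbol for its pull-backs by $f$.
For $0\leq k<n$ put
\[
Z_k(V)=\{\,x\in Y\mid F_k\text{ is not $x$-invariant}\,\}.
\]

\begin{lemma}\label{l:vanish}
If $\chi_a\neq\chi_b$ whenever $a\leq k<b$, then $H_c^*(Z_k(V),\mc K_\chi)=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:diff}(i), $F_k$ is $x$-invariant if and only if
\begin{equation}\label{e:cond}
x_h(R_hF_k)\subset R_hF_k
\end{equation}
for all $h\in H$. Enumerate $H$, and stratify $Z_k(V)$ by the first $h$ for which
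\eqref{e:cond} fails. Fix this $h$. On the corresponding stratum consider the morphism that
records all components of $x$ except $x_{\ov h}$, together with all the flags $R_{h'}F$.
It is enough to prove the vanishing on each fiber of this morphism.

On a fiber, the map $x_h$ and the flag $E=R_hF$ are fixed.
Let $s\leq k$ be the least index with $x_hE_s\not\subset E_k$, and choose a homogeneous
$e\in E_s\setminus E_{s-1}$. Then $x_he\in E_r\setminus E_{r-1}$ for some $r>k$.
Choose a linear form $\lambda$, supported on $V_{\vin(h)}$, with $\lambda(E_{r-1})=0$ and
$\lambda(x_he)=1$. For $z\in\C^\times$ make the substitution
\begin{equation}\label{e:action}
x_{\ov h}\longmapsto x_{\ov h}+(z-1)\,g_{\ov h}\,e\lambda .
\end{equation}
It replaces $g_h$ by $g_h\gamma_h$ and $g_{\ov h}$ by $g_{\ov h}\gamma_{\ov h}$, where
\[
\gamma_h=1+(z-1)\,x_he\lambda,\qquad\gamma_{\ov h}=1+(z-1)\,e\lambda x_h .
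\]
Since $\gamma_{\ov h}e=ze$, the substitutions \eqref{e:action} form an action of $\C^\times$.

The element $\gamma_h$ preserves $E$. It acts by $z$ on $E_r/E_{r-1}$ and trivially on the
other successive quotients. The same holds for $\gamma_{\ov h}$ with $s$ in place of $r$,
because $\lambda x_h(E_{s-1})\subset\lambda(E_k)=0$.
Thus $b_h=R_h^{-1}\gamma_hR_h$ and $b_{\ov h}=R_h^{-1}\gamma_{\ov h}R_h$ lie in $B$.
Under \eqref{e:action}, the element $\Phi$ and the $R_{h'}$ of earlier arrows are multiplied
on the right by $(b_hb_{\ov h}^{-1})^{\pm1}$. The element $R_h$ is multiplied on the right by
$b_{\ov h}^{-1}$ or $b_h^{-1}$, and the $R_{h'}$ of later arrows do not change.
So the action preserves $Y$ and all the flags $R_{h'}F$.
It does not change $x_{\ov h}$ on $E_k$, so it preserves each of the conditions \eqref{e:cond}.
Hence it preserves our fiber.

The action multiplies the coordinates $t_r$ and $t_s$ of $f$ by $z^{\pm1}$ and $z^{\mp1}$,
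and fixes the others. Therefore the fiber is the product of $\C^\times$ with its subset
$\{t_r=1\}$, and $\mc K_\chi$ is an external product whose factor on $\C^\times$ has monodromy
$(\chi_r/\chi_s)^{\pm1}\neq1$. The K\"unneth formula gives the vanishing.
\end{proof}

\begin{proposition}\label{p:vanish}
Let $1\leq k<n$. If $\chi_1=\dots=\chi_k$ and $\chi_b\neq\chi_1$ for $b>k$, then
$H_c^*(X^0,\mc K_\chi)=0$.
\end{proposition}

\begin{proof}
It suffices to prove $H_c^*(Y^0,\mc K_\chi)=0$. Indeed $\ov B$ is connected, so the top
non-zero group of $X^0$ would survive in the Leray spectral sequence of $Y^0\to X^0$.
We argue by induction on $n$.

For $C\subset\{1,\dots,n\}$ with $1\in C$, let $V_C$ be the span of the $e_a$ with $a\in C$.
Let $Y_C\subset Y$ be the locus where the subrepresentation generated by $e_1$ lies in the
Schubert cell $B\cdot V_C$, and let $Y'_C$ be the locus where it equals $V_C$.
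Ordering the $Y_C$ by $|C|$ and then by the Bruhat order, we get a filtration of $Y$ by closed
subsets. A subgroup of $U$ acts simply transitively on $B\cdot V_C$. So $Y_C$ is the product of
$Y'_C$ with an affine space, compatibly with $f$ and with $Z_k(V)$.

We claim that the map taking the diagonal blocks,
\begin{equation}\label{e:vb}
Y'_C\longrightarrow Y^0(V_C)\times Y(V/V_C),
\end{equation}
is a vector bundle. Identify $V/V_C$ with the span of the remaining basis vectors.
Let $\mf n\subset\mf g$ consist of the maps $V/V_C\to V_C$, and let $\mf n^-$ be the opposite block.
Write $x=x_0+\xi$, where $x_0$ is block diagonal and $\xi$ maps $V/V_C$ to $V_C$.
Then $\Phi(x)=\Phi(x_0)+d\Phi_{x_0}(\xi)$. Hence the fiber of \eqref{e:vb} over $x_0$ is the
kernel of the linear map
\[
\xi\longmapsto\Phi(x_0)^{-1}d\Phi_{x_0}(\xi)\in\mf n/(\mf n\cap\mf b).
\]
The dual of the target is $\mf n^-\cap\mf u$. Suppose that $\eta\in\mf n^-\cap\mf u$ is orthogonal
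to the image. Since $d\Phi_{x_0}$ respects the blocks, $\eta$ is orthogonal to the whole image
of $(\Phi^{-1}d\Phi)_{x_0}$. By Lemma~\ref{l:diff} it commutes with $x_0$.
Now $\eta e_1=0$ and $e_1$ generates $V_C$, so $\eta=0$.
The linear map is therefore surjective, and the claim follows.

Let $C$ be a proper subset. If $C\not\subset\{1,\dots,k\}$, then $Y_C\subset Z_k(V)$, and
$H_c^*(Y_C,\mc K_\chi)=0$ by \eqref{e:vb} and the induction hypothesis for $V_C$.
If $C\subset\{1,\dots,k\}$, then $Y'_C\cap Z_k(V)$ is the inverse image of
$Y^0(V_C)\times Z_{k-|C|}(V/V_C)$. In this case $H_c^*(Y_C\cap Z_k(V),\mc K_\chi)=0$ by
Lemma~\ref{l:vanish} for $V/V_C$.
The only remaining stratum of $Z_k(V)$ is the open set $Y^0$. Thus
$H_c^*(Y^0,\mc K_\chi)=H_c^*(Z_k(V),\mc K_\chi)=0$.
\end{proof}

\subsection{Local constancy}

The next lemma belongs to the theory of the Mellin transform of Gabber and Loeser~\cite{GL}.
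We include a proof.

\begin{lemma}\label{l:mellin}
Let $K$ be a bounded constructible complex of $\C$-vector spaces on an algebraic torus.

{\rm (i)} If $H_c^*(K\otimes\mc K)=0$ for all rank one local systems $\mc K$, then $K=0$.

{\rm (ii)} If this holds for all non-trivial $\mc K$, then the cohomology sheaves of $K$ are
locally constant.
\end{lemma}

\begin{proof}
First let the torus be $\C^\times$. A perverse sheaf on it has $H_c^j=0$ for $j\neq0,1$.
So the hypothesis passes to the perverse cohomology sheaves, and we may take $K$ perverse.
The Euler characteristic of $K\otimes\mc K$ is the sum of the dimensions of its vanishing cycles.
Thus $K$ is a shifted local system. If $K\neq0$, some twist of its monodromy has the
eigenvalue $1$, and this twist has non-zero cohomology. This proves both statements in rank one.

Now write the torus as $\C^\times\times T'$, with projection $p$ to $T'$.
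For (i), induction on the rank gives $p_!(K\otimes\mc K)=0$ for every $\mc K$ pulled back from
$\C^\times$. Hence $K$ vanishes on each fiber of $p$.
For (ii), statement (i) gives $p_!(K\otimes\mc K)=0$ for every non-trivial such $\mc K$.
So each cohomology sheaf $\mc H$ of $K$ is locally constant along the fibers of $p$, and likewise
in every coordinate direction. Extend a basis of a stalk of $\mc H$ to sections on a small
polydisc. They remain a basis along each coordinate disc, hence at every point of the polydisc.
\end{proof}

\begin{theorem}\label{t:const}
For $f\colon X^\theta\to T_1$, the sheaves $R^jf_!\Q$ are locally constant on all of $T_1$.
\end{theorem}

\begin{proof}
A non-trivial rank one local system on $T_1$ is the restriction of some $\mc K_\chi$ with $\chi$
non-constant. By Lemma~\ref{l:mellin} we must show that $H_c^*(T_1,f_!\C\otimes\mc K_\chi)=0$.
By Proposition~\ref{p:indep} we may take $\theta=0$, and we may reorder the basis so that the
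indices at which $\chi$ takes one given value come first. Now apply Proposition~\ref{p:vanish}.
\end{proof}

\subsection{The additive case}

Replacing $\Phi^{-1}(B)$ by $\mu^{-1}(\mf b)$, we define $f\colon\mf X^\theta\to\mf t_1$, where
$\mf t_1$ is the Lie algebra of $T_1$, and the nilpotent locus $\mf L^\theta\subset\mf X_0^\theta$.
Proposition~\ref{p:smooth} and \eqref{e:gen} hold with the same proofs, with $\bM$ in place of
$\bMM$ and $y=x$. Let $\Delta\in H^{2\nu}_{\ov T}=H^{2\nu}_{\ov B}$ be the product of the positive roots.
The following proposition collects known results.

\begin{proposition}\label{p:add}
{\rm (i)} The restrictions from $H^*(\mf X^\theta)$ to $H^*(\mf L^\theta)$ and to every
$H^*(\mf X_\zeta^\theta)$ are isomorphisms, and the sheaves $R^jf_!\Q$ are constant.

{\rm (ii)} The tautological map $H^*_{\ov T}\to H^*(\mf X_\zeta^\theta)$ is surjective.
Its kernel $\tilde J$ does not depend on $\zeta$ or $\theta$.

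{\rm (iii)} The ideal $J=\{\,P\in H^*_{\ov G}\mid\Delta P\in\tilde J\,\}$ satisfies
Theorem~\ref{t:B}{\rm (iii)}.
\end{proposition}

\begin{proof}
(i) The variety $\mf X^\theta$ is projective over the cone $\bM\GIT G$. So it is semiprojective
for the scaling action, with core $\mf L^\theta$, and $f$ is smooth and homogeneous of weight $2$.
The first assertion follows from \cite[\S1.3]{HR2}, applied to $\mf X^\theta$ and to its
restrictions to lines through $0$. The second follows by Poincar\'e duality on the fibers.

(ii) By (i) and \eqref{e:gen} it is enough to prove surjectivity for $\mf X_0^0$.
Attach to each vertex $i$ a leg with dimensions $v_i-1,\dots,1$. Let $*$ be the end of the leg
at the vertex of $e_1$, or that vertex itself if its dimension is $1$.
Take the stability parameter $\mathbf e_*-\frac1n\sum_{i\in I}\mathbf e_i$, where the
$\mathbf e_i$ are the coordinate vectors, and add a small generic perturbation that is positive
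on the legs. In a semistable solution of the preprojective relation the maps pointing toward $I$
are injective, since a kernel would generate a subrepresentation supported on a leg.
So the legs reduce to $T^*(G/B)$ as in \cite[\S7]{Nak}, and a solution amounts to a point
$x\in\mu^{-1}(\mf u)$ modulo $B$. A proper invariant subspace of $V$ destabilizes it exactly when
it contains $e_1$. Thus $\mf X_0^0$ is a smooth Nakajima quiver variety with framing vertex $*$,
up to a factor $\C^2$ for each loop at $*$. The cohomology of such a variety is generated by
tautological classes~\cite[Theorem 1.2]{MN1}.

(iii) The Weyl group of $G$ acts on $\mu^{-1}(\mf t_1^\gen)/\ov T$, and hence by parallel transport
on $H^*(\mf X^\theta_\zeta)$ for generic $\zeta$. The tautological map is equivariant.
By \cite[Corollary 1.6]{HLR2}, the sign components of this action satisfy
\[
A_\bv(u)=\sum_j\dim H_c^{2j}(\mf X_\zeta^\theta)_{\mathrm{sgn}}\;u^{j-d/2-\nu}.
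\]
The sign component of $H^*_{\ov T}$ is $\Delta H^*_{\ov G}$. Hence
$(H^*_{\ov G}/J)^{2k}\simeq H^{2k+2\nu}(\mf X_\zeta^\theta)_{\mathrm{sgn}}$, and this space is dual to
the one with $j=d+\nu-k$ in the sum.
\end{proof}

The map $\psi$ of Theorem~\ref{t:Yam} preserves invariant subspaces, and $\Phi(x)\in U$ if and only if
$\mu(\psi(x))\in\mf u$. So it induces a homeomorphism $L^\theta\simeq\mf L^\theta$ compatible with the
principal $\ov B$-bundles. Consequently
\begin{equation}\label{e:L}
H^*(L^\theta)=H^*_{\ov T}/\tilde J .
\end{equation}
Tautological classes are pure, so the restriction $\PH^*(X_1^\theta)\to H^*(L^\theta)$ is surjective.
In the next section we prove that it is injective.

\section{Pure cohomology of the varieties with a flag}\label{s4}

\subsection{Loops and handles}

Let $M$ be one of the smooth varieties $X_t^\theta$ and $\MMs_{q,\theta}(V)$. Let $M^\ell\subset M$ be
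the open set where $x_h$ is invertible for every loop $h\in\Omega$. For such a loop write $a=x_h$ and
$b=x_{\ov h}$. On $M^\ell$ we can replace $b$ by the invertible matrix $c=a^{-1}+b$, and then
\begin{equation}\label{e:comm}
(1+ab)(1+ba)^{-1}=aca^{-1}c^{-1}.
\end{equation}

\begin{lemma}\label{l:move}
The restriction $\PH^*(M)\to\PH^*(M^\ell)$ is an isomorphism.
\end{lemma}

\begin{proof}
Only injectivity needs proof. We treat one loop at a time, replacing $M$ by the open set where the
loops already treated are invertible. Let $\alpha\in\PH^k(M)$ vanish on $\{\det a\neq0\}$.
Consider the following open subsets of $M\times\P^1$:
\[
O=\{\,z\neq\infty,\ \det(1+zb)\neq0\,\},\qquad
O'=\{\,z=\infty\ \text{or}\ \det(a-z)\neq0\,\}.
\]
On $O$ put $a'=a(1+zb)+z$. Then
\[
1+a'b=(1+ab)(1+zb),\qquad1+ba'=(1+ba)(1+zb),
\]
so replacing $a$ by $a'$ does not change $\Phi$. It does not change the invariant subspaces either,
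since $a=(a'-z)(1+zb)^{-1}$. We get an automorphism $\tau$ of $O$, which is the identity on
$M\times\{0\}$ and maps $O\cap\{\det a\neq0\}$ onto $O\cap O'$.

Pull $\alpha$ back to $O$ and transport it by $\tau$. The resulting class in $\PH^k(O)$ vanishes on
$O\cap O'$. Apply $W_k$ to the Mayer--Vietoris sequence. It shows that this class and the zero class on
$O'$ are the restrictions of one class in $\PH^k(O\cup O')$. The latter extends to $M\times\P^1$
because it is pure. The extension restricts to $\alpha$ on $M\times\{0\}\subset O$ and to $0$ on
$M\times\{\infty\}\subset O'$. Hence $\alpha=0$.
\end{proof}

\subsection{Quiver with one vertex}

We say that a quiver has {\em property} (P) if $\PH^*(X_1^0)\to H^*(L^0)$ is an isomorphism for every
$V$ and every ordered homogeneous basis.

Let $Q$ have one vertex and $g\geq1$ loops, and take $t\in T_1^\gen$ and $\zeta\in\mf t_1^\gen$.
By \eqref{e:gen} and \eqref{e:comm}, $\mc R=(X_t^0)^\ell$ is the generic $\GL_n$-character variety of a
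surface of genus $g$ with one puncture and regular semisimple monodromy. Its additive analogue is
$\mc Q=\mf X_\zeta^0$. Both are smooth affine varieties of even dimension $\delta=d+2\nu$.
We use the following two results.
\begin{enumerate}
\item[(a)] The weights of $H_c^*(\mc R)$ are even, and for all $m,j\geq0$ there is an isomorphism
$\Gr^W_{\delta-2m}H_c^j(\mc R,\C)\simeq\Gr^W_{\delta+2m}H_c^{j+2m}(\mc R,\C)$.
This is the curious hard Lefschetz theorem of Mellit~\cite[\S1.5]{Mel3}.
\item[(b)] The function $\mathbb H(z,w)$ attached in \cite{HLR1} to the genus $g$ and the partition $(1^n)$
satisfies $\mathbb H(z,w)=\mathbb H(w,z)=\mathbb H(-z,-w)$, and it is a polynomial~\cite{Mel1}. Moreover
\[
\sum_j\dim H_c^j(\mc R)\,u^j=u^\delta\,\mathbb H(-1,u),\qquad
\sum_j\dim H_c^j(\mc Q)\,u^j=u^\delta\,\mathbb H(0,u),
\]
by \cite{Mel2} and \cite[Theorem 1.3.1]{HLR1} respectively.
\end{enumerate}

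\begin{proposition}\label{p:one}
A quiver with one vertex and $g\geq1$ loops has property {\rm (P)}.
\end{proposition}

\begin{proof}
The space $\PH^k(\mc R)$ is dual to $\Gr^W_{2\delta-k}H_c^{2\delta-k}(\mc R)$, and it vanishes unless $k$ is
even and $k\leq\delta$. By (a) it has the dimension of $\Gr^W_kH_c^\delta(\mc R)$.
The weights of $H_c^\delta(\mc R)$ are at most $\delta$, so (b) gives
\[
\dim\PH^*(\mc R)=\dim H_c^\delta(\mc R)=\mathbb H(-1,0)=\mathbb H(0,1)=\dim H^*(\mc Q).
\]
By Theorem~\ref{t:const}, Lemma~\ref{l:family} and Lemma~\ref{l:move}, we have
\[
\dim\PH^*(X_1^0)=\dim\PH^*(X_t^0)=\dim\PH^*(\mc R).
\]
By Proposition~\ref{p:add} and \eqref{e:L}, we have $\dim H^*(\mc Q)=\dim H^*(L^0)$.
So the surjection $\PH^*(X_1^0)\to H^*(L^0)$ is an isomorphism.
\end{proof}

\subsection{Arbitrary quiver}

For a function $w\colon\Omega\to\Z$, let $Q_w$ be the quiver with vertex set $I\times\Z$ and arrows
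$(h,m)\colon(\vout(h),m)\to(\vin(h),m+w_h)$. We consider only finite dimensional graded spaces for it.
We order its arrows first by $h$ and then by $m$, increasingly if $w_h\geq0$ and decreasingly otherwise.

\begin{lemma}\label{l:loc}
If $Q$ has property {\rm (P)}, then so does $Q_w$.
\end{lemma}

\begin{proof}
Let $A=\C^\times$ act on $x_h$ with weight $w_h$ and on $x_{\ov h}$ with weight $-w_h$, for $h\in\Omega$.
This action commutes with $G$ and fixes $\Phi$. So $A$ acts on $X=X_1^0$ and on $L=L^0$.
Write $H^*(BA)=\Q[u]$. In the Gysin sequence
\[
H_A^{k-2}(X)(-1)\xrightarrow{\ u\ }H_A^k(X)\longrightarrow H^k(X)\longrightarrow H_A^{k-1}(X)(-1),
\]
the last term has weights $>k$. Hence $\PH_A^*(X)/u\,\PH_A^*(X)=\PH^*(X)$.
By \eqref{e:L}, $L$ has no odd cohomology, so $H_A^*(L)$ is free over $\Q[u]$ with quotient $H^*(L)$.
By property (P) and the graded Nakayama lemma, $\PH_A^*(X)\to H_A^*(L)$ is an isomorphism.
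In large degrees the localization theorem identifies this map with
$\PH^*(X^A)\otimes\Q[u]\to H^*(L^A)\otimes\Q[u]$. Therefore
\begin{equation}\label{e:fixed}
\PH^*(X^A)\xrightarrow{\ \sim\ }H^*(L^A).
\end{equation}

If $[x]\in X^A$, there is a unique homomorphism $\rho\colon A\to\ov B$ with
$z\cdot x=\rho(z)x\rho(z)^{-1}$. Its conjugacy class is locally constant on $X^A$ and contains a
homomorphism of the form $\rho(z)e_a=z^{m_a}e_a$. The integers $m_a$ refine the grading of $V$ to a
grading by $I\times\Z$. The equation $z\cdot x=\rho(z)x\rho(z)^{-1}$ says that $x$ is a representation
of the double of $Q_w$. With our order, the maps $\Phi$ of the two quivers agree on such points.
So do the conditions that $e_1$ generates $V$ and that $x$ is nilpotent.
The centralizer of $\rho$ in $B$ is the Borel subgroup for $Q_w$.
Thus the open and closed part of $(X^A,L^A)$ belonging to $\rho$ is the pair $(X_1^0,L^0)$ for $Q_w$.
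Every graded space for $Q_w$ with an ordered basis arises in this way, so \eqref{e:fixed} proves the lemma.
\end{proof}

\begin{theorem}\label{t:flag}
Let $Q$, $V$ and $\theta$ be arbitrary.

{\rm (i)} The restriction $\PH^*(X_1^\theta)\to H^*(L^\theta)$ is an isomorphism.

{\rm (ii)} For every $t\in T_1$, the tautological map induces
$H^*_{\ov T}/\tilde J\simeq\PH^*(X_t^\theta)$.
\end{theorem}

\begin{proof}
Identify all vertices of $Q$, and add a loop if there are no arrows. The resulting quiver has
property (P) by Proposition~\ref{p:one}. Choose distinct integers $m_i$ for $i\in I$, and apply
Lemma~\ref{l:loc} with $w_h=m_{\vin(h)}-m_{\vout(h)}$ (and weight $0$ on an added loop).
The full subquiver $Q'$ on the vertices $m_i$ then has property (P). It consists of $Q$ and some further
arrows. Apply the lemma to $Q'$, with weight $0$ on the arrows of $Q$ and weight $1$ on the others.
The full subquiver on $I\times\{0\}$ is $Q$, with its given order. So $Q$ has property (P).

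This is (i) for $\theta=0$. By proper base change, the map in (i) is
\[
W_kH^k(N_0\times\{1\},\pi_*\Q)\longrightarrow\mc H^k(\pi_*\Q)_{([0],1)} .
\]
So Proposition~\ref{p:indep} gives (i) for every $\theta$.
Statement (ii) for $t=1$ follows from (i) and \eqref{e:L}. By Theorem~\ref{t:const} and
Lemma~\ref{l:family}, neither the kernel of the tautological map nor $\dim\PH^*(X_t^\theta)$ depends on $t$.
\end{proof}

\section{The smooth case}\label{s5}

\subsection{Removing the flag}

Let $q^\bv=1$, and regard $q$ as a point of $T_1$. Let $X^{\rm s}\subset X_q^\theta$ be the open set where $x$ is
$\theta$-stable, and let $D\subset X^{\rm s}$ be the closed subset where $\Phi(x)=q$. We have maps
\[
\MMs_{q,\theta}(V)\xleftarrow{\ p\ }D\xrightarrow{\ \iota\ }X^{\rm s}.
\]
A stable point satisfies the condition on $e_1$ for every flag, so $p$ is a bundle with fiber $G/B$.
By Lemma~\ref{l:diff}, $\Phi\colon\bMM\to G_1$ is a submersion at stable points. Hence $D$ is the transversal
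zero locus of the section $q^{-1}\Phi-1$ of the vector bundle associated with $\mf u$.
This bundle has Euler class $\Delta$, and $\int_{G/B}\Delta=\pm\prod_iv_i!$. Therefore
\begin{equation}\label{e:springer}
p_*\iota^*\iota_*p^*=\pm\prod_iv_i!\quad\text{on }H^*(\MMs_{q,\theta}(V)).
\end{equation}

The next statement is the theorem of \cite{MN2} without its connectedness hypothesis.

\begin{proposition}\label{p:taut}
For all $q$ and $\theta$, the map $H^*_{\ov G}\to\PH^*(\MMs_{q,\theta}(V))$ is surjective.
\end{proposition}

\begin{proof}
We may assume $q^\bv=1$. By Theorem~\ref{t:flag}, $H^*_{\ov T}$ surjects onto $\PH^*(X^{\rm s})$.
By \eqref{e:springer}, $p_*\iota^*$ maps $\PH^{k+2\nu}(X^{\rm s})$ onto $\PH^k(\MMs_{q,\theta}(V))$.
It takes tautological classes to tautological classes, because $p$ is a pull-back of $B\ov B\to B\ov G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:B}]
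Take $J$ as in Proposition~\ref{p:add}, so that (iii) holds. Under the hypothesis of (i), $D$ is the whole
zero locus of $q^{-1}\Phi-1$ in $X_q^\theta$. So we may use $X_q^\theta$ in place of $X^{\rm s}$ above.
For $P\in H^*_{\ov G}$ we have $\iota_*p^*P=\Delta P$ in $H^*(X_q^\theta)$, and $\iota_*p^*$ is injective by
\eqref{e:springer}. By Theorem~\ref{t:flag}(ii), $P$ vanishes on $\MM_{q,\theta}(V)$ if and only if
$\Delta P\in\tilde J$. With Proposition~\ref{p:taut} this proves (i).
The proof of (ii) is the same, with the section $\mu-\zeta$ on $\mf X_\zeta^\theta$ and
Proposition~\ref{p:add}(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conn}{\rm (i), (ii)}]
Statement (i) is Proposition~\ref{p:taut} in degree $0$. The proof of Theorem~\ref{t:B}(i) applies also when
$\MM_{q,\theta}(V)$ is empty, and then it gives $A_\bv=0$. By Kac's theorem, this happens only if $\bv$ is not
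a root (see also \cite[Theorem 1.4]{HLR2}).
\end{proof}

\subsection{Character varieties}

Let $\mc C_1,\dots,\mc C_k\subset\GL_r(\C)$ be semisimple conjugacy classes. Assume that they are
{\em generic}: the product of all their eigenvalues is $1$, and for $0<r'<r$ no choice of $r'$ eigenvalues
from each class has product $1$. For $g\geq0$ put
\[
\mc R=\Bigl\{\,a_j,c_j\in\GL_r(\C),\ M_i\in\mc C_i\ \Bigm|\
\prod_{j=1}^ga_jc_ja_j^{-1}c_j^{-1}\prod_{i=1}^kM_i=1\,\Bigr\}\GIT\GL_r(\C).
\]
Let $Q$ be the associated star-shaped quiver with $g$ loops at the center, and let $V$ and $q$ be
determined by the multiplicities and the distinct eigenvalues as in \cite[\S4.1, \S4.4]{Yam}.

\begin{corollary}\label{c:char}
{\rm (i)} We have $\PH^*(\mc R)\simeq H^*_{\ov G}/J$. In particular
\[
\sum_j\dim\PH^{2j}(\mc R)\,u^{d/2-j}=A_\bv(u).
\]

{\rm (ii)} Let $g=0$ and $\mc C_i=\exp\mc O_i$, where the $\mc O_i$ are semisimple adjoint orbits whose traces
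sum to zero. Assume that distinct eigenvalues of each $\mc O_i$ have distinct exponentials. Then the monodromy map
from $\mc Q=\{A_i\in\mc O_i\mid\sum A_i=0\}\GIT\GL_r(\C)$ to $\mc R$ induces a ring isomorphism
$\PH^*(\mc R)\simeq H^*(\mc Q)$.
\end{corollary}

\begin{proof}
By the correspondence between legs and conjugacy classes (\cite{CS}, \cite[\S4.1]{Yam}), genericity and
\eqref{e:det} give $\MM_{q,0}(V)=\MMs_{q,0}(V)$, and \eqref{e:comm} gives $\mc R=\MMs_{q,0}(V)^\ell$.
So (i) follows from Theorem~\ref{t:B} and Lemma~\ref{l:move}.

In (ii) we have likewise $\mc Q=\M_{\zeta,0}(V)=\Ms_{\zeta,0}(V)$. The principal $\ov G$-bundles over $\mc Q$ and
$\mc R$ parametrize tuples of matrices together with bases of certain sums of their eigenspaces.
By the assumption on the eigenvalues, the normalized local solution at the $i$-th pole depends holomorphically
on $A=(A_i)$. So the monodromy is $M_i=\gamma_i(A)\exp(A_i)\gamma_i(A)^{-1}$, with $\gamma_i$ holomorphic and
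equivariant. The $\gamma_i$ lift the monodromy map to the principal bundles.
Hence it is compatible with the tautological maps, and Theorem~\ref{t:B} applies.
\end{proof}

\section{The singular case}\label{s6}

\subsection{A locally trivial family}

Let $\zeta$ be non-resonant and $q=\exp\zeta$. Put
\[
\Lambda=\{\,0\leq\alpha\leq\bv\mid\theta\cdot\alpha=0,\ \zeta\cdot\alpha=0\,\}
=\{\,0\leq\alpha\leq\bv\mid\theta\cdot\alpha=0,\ q^\alpha=1\,\}.
\]
If $\bv\notin\Lambda$, both varieties in Theorem~\ref{t:A} are empty by \eqref{e:det}. So we assume
$\bv\in\Lambda$. Let $\mf s=\Lambda^\perp\subset\C^I$. It is defined over $\Q$, so $S=\exp\mf s$ is a subtorus.
Let $S^\circ\subset S$ be the open set of those $s$ for which $0\leq\alpha\leq\bv$, $\theta\cdot\alpha=0$ and
$s^\alpha=1$ imply $\alpha\in\Lambda$. It contains $q$.
The varieties $\MM_{s,\theta}(V)$ are the fibers of a closed subset
\[
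\MM_S(V)\subset N_\theta(V)\times S.
\]
Its stable locus $\MMs_S(V)$ is smooth over $S$.

\begin{lemma}\label{l:triv}
Near any point over $S^\circ$, the reduced space $\MM_S(V)$ is analytically isomorphic over $S$ to the product of
an open subset of the fiber with an open subset of $S$.
\end{lemma}

\begin{proof}
Represent the point by $(x,s)$ with $x$ polystable, and let $\theta'\in\mf s\cap\Z^I$.
An $x$-invariant subspace $V'$ with $\theta\cdot\dim V'=0$ has $\dim V'\in\Lambda$ by \eqref{e:det}, hence
$\theta'\cdot\dim V'=0$. So $x$ is $(m\theta+\theta')$-semistable for large $m$, as well as $m\theta$-semistable.
The same holds for $y$ by Lemma~\ref{l:diff}(i). By \cite{King}, a ratio of two semi-invariants gives a function
$\sigma$, regular and invertible on an invariant neighborhood of $y$, of weight
$\prod_i\det(g_i)^{c\theta'_i}$ with $c\neq0$.

Write $c^{-1}d\log\sigma=\sum_{h\in H}\Tr(\beta_h\,dy_h)$. The $\beta_h$ are equivariant regular functions.
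Evaluating this form on the infinitesimal action of $\mf g$ gives $\sum_h[y_h,\beta_h]=\theta'$.
By Lemma~\ref{l:diff}(ii) we obtain a $G$-invariant vector field, on an invariant neighborhood of $x$,
with $\Phi^{-1}\delta\Phi=\theta'$. Combine it with the vector field $s^{-1}\delta s=\theta'$ on $S$.
Then $\delta(\Phi-s)=(\Phi-s)\theta'$, so the equation $\Phi=s$ is preserved.

Since the orbit of $x$ is closed in the semistable locus, we may take the neighborhood to be saturated.
The vector field then descends to a derivation of $\MM_S(V)$ near our point, lifting the field $\theta'$ on $S$.
Let $\theta'$ run through a basis of $\mf s$. Composing the local flows of these derivations gives the
product structure.
\end{proof}

Let $\mc Z$ be the closure of the part of $\MM_S(V)$ over $S^\circ$, and put $\mc I=\IC_{\mc Z}$.
By Lemma~\ref{l:triv},
\begin{equation}\label{e:fiber}
\mc I|_s=\IC_{\MM_{s,\theta}(V)}\qquad\text{for }s\in S^\circ .
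\end{equation}
This holds for mixed Hodge modules too, since an intermediate extension is determined by its generic restriction.

\subsection{Direct summands}

Let $V=V^1\oplus\dots\oplus V^r$ with $\dim V^j\in\Lambda\setminus\{0\}$. The torus $S$ maps to the torus $T_1$
of each $V^j$. Let $\widehat X$ be the fiber product over $S$ of the pull-backs of the families $X^\theta(V^j)$.
It is smooth over $S$. Let $\Pi$ be the composite
\[
\widehat X\xrightarrow{\ \Pi'\ }\prod_jN_\theta(V^j)\times S\xrightarrow{\ \oplus\ }N_\theta(V)\times S .
\]
The map $\Pi'$ is projective, and the direct sum map $\oplus$ is finite. Indeed, for $\theta=0$ the latter is a base
change of a homogeneous map of cones under which only the vertex maps to the vertex. It is therefore proper for every
$\theta$, and its fibers are finite by the Jordan--H\"older theorem.

\begin{lemma}\label{l:summand}
For each irreducible component $Z$ of $\mc Z$ there are such a decomposition and an integer $m$ for which
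$\IC_Z(-m)[-2m]$ is a direct summand of $\Pi_*\Q$.
\end{lemma}

\begin{proof}
Let $\widehat\MM$ be the fiber product over $S$ of the $\MMs_S(V^j)$. It is smooth over $S$, so its part over
$S^\circ$ is dense and $\oplus$ maps it into $\mc Z$. Conversely, each point of $\mc Z$ over $S^\circ$ is a direct
sum of stable representations with dimension vectors in $\Lambda$. There are only finitely many types of
decomposition. So for one of them $Z=\oplus(Z')$, where $Z'$ is the closure of a connected component of $\widehat\MM$.
As $\oplus$ is finite, $\IC_Z$ is a direct summand of $\oplus_*\IC_{Z'}$.

Restrict $\Pi'$ to the open set where all $r$ representations are stable; $\widehat\MM$ is closed in this open set.
As in \S\ref{s5}, the equations $\Phi=s$ cut out transversally a subvariety $\iota\colon D\to\widehat X$, and
$p\colon D\to\widehat\MM$ is a bundle whose fiber is a product of flag varieties. The codimension $m$ of $D$
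equals the dimension of this fiber. The pull-back and Gysin maps are morphisms of complexes of mixed Hodge modules
\[
\Q_{\widehat\MM}\xrightarrow{\ \iota_*p^*\ }\Pi'_*\Q(m)[2m]\xrightarrow{\ p_*\iota^*\ }\Q_{\widehat\MM},
\]
and their composite is a non-zero integer, as in \eqref{e:springer}. By the decomposition theorem for $\Pi'$,
the complex $\IC_{Z'}(-m)[-2m]$ is a direct summand of $\Pi'_*\Q$. Now apply $\oplus_*$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{t:A}]
By Theorem~\ref{t:const}, base change and the K\"unneth formula, each map $\Pi$ satisfies the hypotheses of
Lemma~\ref{l:family}. With Lemma~\ref{l:summand} and \eqref{e:fiber} this gives
\begin{equation}\label{e:1}
\dim\PIH^k(\MM_{q,\theta}(V))=\dim W_kH^k(N_\theta,\mc I|_1).
\end{equation}
The inverse image of $N_\theta^\nil\times\{1\}$ under $\Pi$ is $\prod_jL^\theta(V^j)$.
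By Theorem~\ref{t:flag}(i) and the K\"unneth formula, the restriction
\[
W_kH^k(N_\theta,\mc F|_1)\longrightarrow H^k(N_\theta^\nil,\mc F|_1)
\]
is an isomorphism for $\mc F=\Pi_*\Q$ and all $k$. This property is preserved by direct sums, by direct summands,
and by the operation $(m)[2m]$. Hence
\begin{equation}\label{e:2}
W_kH^k(N_\theta,\mc I|_1)\xrightarrow{\ \sim\ }H^k(N_\theta^\nil,\mc I|_1).
\end{equation}

Define the additive family $\M_{\mf s}(V)\subset(\bMss_\theta\GIT G)\times\mf s$, the open set
$\mf s^\circ\ni\zeta$, the closure $\mc Z'$ and the complex $\mc I'=\IC_{\mc Z'}$ in the same way.
Lemmas~\ref{l:triv} and \ref{l:summand} hold for them, with $y=x$ and $\delta\mu$ in place of $\Phi^{-1}\delta\Phi$.
We repeat the argument above, using Proposition~\ref{p:add}(i) in place of Theorems~\ref{t:const} and \ref{t:flag}.
It gives
\begin{equation}\label{e:3}
\dim\IH^k(\M_{\zeta,\theta}(V))=\dim H^k(\mc I'|_0),\qquad
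H^k(\mc I'|_0)\xrightarrow{\ \sim\ }H^k(N_\theta^\nil,\mc I'|_0).
\end{equation}

Finally we apply Theorem~\ref{t:Yam}. Since $\psi$ is equivariant and preserves semistability, $\psi\times\log$
induces an analytic isomorphism from a neighborhood of $N_\theta^\nil\times\{1\}$ onto a neighborhood of
$N_\theta^\nil\times\{0\}$. It takes $\MM_S(V)$ to $\M_{\mf s}(V)$, and near $1$ the logarithm takes $S^\circ$ to
$\mf s^\circ$. So it takes $\mc Z$ to $\mc Z'$. The intersection complex depends only on the analytic space, whence
\begin{equation}\label{e:4}
H^k(N_\theta^\nil,\mc I|_1)\simeq H^k(N_\theta^\nil,\mc I'|_0).
\end{equation}
Statement (ii) follows from \eqref{e:1}--\eqref{e:4}.
If $\zeta=0$, then $1\in S^\circ$ and $0\in\mf s^\circ$. So $\mc I|_1$ and $\mc I'|_0$ are the intersection complexes
of $\MM_{1,\theta}(V)$ and $\M_{0,\theta}(V)$. The isomorphisms in \eqref{e:2}, \eqref{e:4} and \eqref{e:3} then
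compose to the restriction of \eqref{e:map} to the pure part. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conn}{\rm (iii)}]
The space $\IH^0$ is pure, and its dimension is the number of irreducible components.
The variety $\M_{\zeta,\theta}(V)$ is empty or irreducible~\cite{BS}. Apply Theorem~\ref{t:A}(ii) with $k=0$.
\end{proof}

\end{document}
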